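\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\hh}{\mathbf h}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\ext}{ext}

\title{The limiting interval of fluctuation of the singular values\\ of submatrices of random matrices with independent columns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be an $n\times N$ matrix whose columns are independent copies of an isotropic vector $X$. For $m,n,N$ proportional, we find the exact asymptotics of the extreme singular values over all $n\times m$ submatrices, and hence of the restricted isometry constants. For log-concave $X$, the lower end has the Gaussian limit, while the upper end is given by a variational formula in the one-dimensional marginals of $X$. A general formula covers heavy-tailed vectors with $2+\eps$ moments and concentrated quadratic forms. The main step shows that the marginals of such a vector are jointly Gaussian up to a family of $e^{o(n)}$ of them.
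\end{abstract}

\section{Introduction and main results}

Let $X$ be an isotropic random vector in $\R^n$, that is $\E XX^\top=I$, and let $A$ be the matrix whose columns $X_1,\dots,X_N$ are independent copies of $X$. Put
\[
s_\pm=\ext\{|Ax|:\ |x|=1,\ |\supp x|\le m\}.
\]
Throughout, $\ext$ means $\max$ with the upper sign and $\min$ with the lower sign. For $m\le n$, $[s_-,s_+]$ is the smallest interval containing the singular values of all $n\times m$ submatrices of $A$. The restricted isometry constant of Cand\`es and Tao \cite{CT} is
\[
\delta_m(A/\sqrt n)=\max\{s_+^2/n-1,\ 1-s_-^2/n\}.
\]
We determine $s_\pm$ up to $o(\sqrt N)$ in the regime
\[
N\to\infty,\qquad n/N\to\alpha\in(0,\infty),\qquad m/N\to\kappa\in(0,1],
\]
which is assumed in the whole paper. The law of $X$ depends on $N$.

For columns with dependent coordinates, $\delta_m$ was estimated in \cite{ALPT} in the log-concave and subexponential cases. Gu\'edon, Litvak, Pajor and Tomczak-Jaegermann \cite{GLPT} estimated it for $p>4$ under the hypothesis
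\[
\mathbf H(p):\qquad \p(|\la X,y\ra|\ge t)\le\tau t^{-p}\quad\text{for all }|y|=1,\ t>0,
\]
where $\tau$ is fixed. Tikhomirov \cite{Ti} bounded $\|A\|$ for all $p>2$. These results hold up to unspecified constants. Exact limits were known for the whole matrix, $m=N$, by the Bai--Yin theorem \cite{BY} and its extension to dependent coordinates \cite{ChT}. For independent entries they were also known in regimes where $m$ is fixed or grows slowly \cite{CJL,DJPY}. In the proportional regime there is a sequence of improving bounds for Gaussian matrices \cite{CT,BCT,BT,St} and a replica symmetric estimate \cite{SK}. We know of no earlier determination of the limits.

Our second hypothesis is the usual condition for the Marchenko--Pastur law (see \cite{Ya}):
\[
\mathbf Q:\qquad \Delta:=\frac1n\sup_{\|B\|\le1}\E\,|\la BX,X\ra-\operatorname{tr}B|\longrightarrow0 .
\]

The answer involves a one-dimensional variational problem. For a bounded non-decreasing $\gamma:[0,1)\to[0,\infty)$ and a real random variable $h\in L_2$, let
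\begin{align*}
\cE_\pm(\gamma)&=\inf_D\ \frac12\Big(D+\alpha\int_0^1\frac{dt}{D\pm\int_t^1\gamma}\Big),\\
w(\gamma,h)&=\sup\ \E\Big[Y(h+B_1)+\frac12\int_0^1\gamma(t)\,\big(\E[Y|\cF_t]\big)^2dt\Big].
\end{align*}
The infimum is over those $D$ for which the denominator is positive on $[0,1]$. The supremum is over all filtered probability spaces carrying an $(\cF_t)$-Brownian motion $B$, an $\cF_0$-measurable copy of $h$, and a variable $Y$ with $\E Y^2=1$ and $\p(Y\ne0)\le\kappa$. For $r>0$ and $z$ in the Euclidean ball $B_2^n$, set
\[
P_\pm(h,r)=\pm\, r\inf_\gamma\{w(\gamma,h/r)\pm\cE_\pm(\gamma)\},\qquad
\Lambda_\pm(z)=P_\pm\big(\la X,z\ra,\sqrt{1-|z|^2}\big).
\]
By Theorem~\ref{gauss} below, $P_\pm$ is Lipschitz in $(h,r)$, and we extend it to $r=0$ by continuity. The numbers $\Lambda_\pm(0)$ depend only on $\alpha$ and $\kappa$. They are the limits of $s_\pm/\sqrt N$ for Gaussian matrices.

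\begin{theorem}\label{main1}
Assume one of the following.
\begin{enumerate}
\item[(i)] $X$ is centered and log-concave.
\item[(ii)] The coordinates of $X$ are independent copies of a fixed centered variable with a finite moment of order $p>4$.
\item[(iii)] The marginals of $X$ are uniformly subgaussian, $\mathbf Q$ holds, and $\max_j\big||X_j|^2/n-1\big|\to0$ in probability.
\end{enumerate}
Then, in probability,
\[
\frac{s_-}{\sqrt N}\longrightarrow\Lambda_-(0),\qquad\qquad
\frac{s_+}{\sqrt N}-\max_{z\in B_2^n}\Lambda_+(z)\longrightarrow0 .
\]
\end{theorem}

Thus the lower end is universal in these classes, and the upper end depends only on the laws of the one-dimensional marginals. For general heavy-tailed vectors there is one more effect: a few columns may themselves point in directions whose marginals are not Gaussian. The next theorem shows that nothing else can happen.

\begin{theorem}\label{main2}
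Assume $\mathbf H(p)$ for some $p>2$, assume $\mathbf Q$, and assume that $\p(\max_j|X_j|\le C\sqrt n)\to1$ for some $C$. If $k/N\to0$ sufficiently slowly, then in probability
\[
\frac{s_\pm}{\sqrt N}-\ext_{\substack{u\in B_2^N\\|\supp u|\le k}}\ \max_{z\in B_2^n}
\Big\{\frac{\la z,Au\ra}{\sqrt N}+\sqrt{1-|u|^2}\,\Lambda_\pm(z)\Big\}\longrightarrow0 .
\]
\end{theorem}

The dependence on $o(N)$ sample points cannot be removed in this generality (Section~\ref{opt}). We obtain no rates of convergence.

The main new ingredient is Theorem~\ref{structure}. The central limit theorems of \cite{Su,DF,K1} say that most marginals of a high-dimensional vector are nearly Gaussian. This does not suffice here, because we optimize over all directions. We show that under $\mathbf Q$ \emph{every} marginal splits into an independent Gaussian part and one of $e^{o(n)}$ exceptional marginals, and that the splitting respects joint laws. Replacing columns one at a time, as is done for Gaussian directions in \cite{MS}, we reduce the problem to a Gaussian matrix in an external field. For independent entries, related universality results for restricted singular values are in \cite{OT}.

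The Gaussian problem is a spin glass. Formulas of Parisi type were recently obtained for non-convex multi-species Ising models \cite{CIM}, for the Hopfield model with Gaussian \cite{CCM} and Bernoulli \cite{ABC} patterns, and for orthogonally invariant Ising models and perceptrons \cite{OA,CM}. We need a version for sparse vectors, with both signs and a random field. We prove it by Guerra's interpolation \cite{Gu}, the Aizenman--Sims--Starr scheme \cite{ASS} and Panchenko's ultrametricity theorem \cite{Pa}, and claim no novelty for this method.

Section~\ref{marg} contains the theorem on marginals. In Section~\ref{rip} we state the Gaussian formula and prove Theorem~\ref{main2}. Theorem~\ref{main1} is deduced in Section~\ref{ens}. The proof of the Gaussian formula is postponed to Section~\ref{gproof}, and Section~\ref{opt} gives two examples.

\section{Marginals of a random vector}\label{marg}

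We write $g$ for a standard Gaussian vector independent of $X$, and $P_E$ for the orthogonal projection onto $E$. The letters $c,C$ denote positive constants independent of $N$. A sequence of finite sets $\cK\subset B_2^n$ is \emph{small} if $\log|\cK|=o(n)$. We write $e\perp\cK$ if $\max_{v\in\cK}|\la e,v\ra|=o(1)$, uniformly in all parameters on which $e$ depends.

Two sequences of processes $\xi,\xi'$ with the same index set are \emph{equivalent} if, for all fixed $L$ and $R$,
\[
\sup_{y^1,\dots,y^L}\ \sup_{|t_l|\le R}\Big|\E e^{i\sum_lt_l\xi(y^l)}-\E e^{i\sum_lt_l\xi'(y^l)}\Big|\longrightarrow0 .
\]
When second moments are bounded, tightness gives the same conclusion for uniformly bounded Lipschitz functions of $L$ values of the process.

\begin{theorem}\label{structure}
Let $X$ be isotropic and satisfy $\mathbf Q$. There are maps $a,b:B_2^n\to B_2^n$ with $|a|^2+|b|^2\le1$ such that the range of $a$ is small and the processes
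\[
\la X,y\ra\qquad\text{and}\qquad\la X,a(y)\ra+\la g,b(y)\ra,\qquad y\in B_2^n,
\]
are equivalent. Given a small set $\cK$, one can also require $y-a(y)\perp\cK$.
\end{theorem}

We measure the failure of Gaussian integration by parts by
\begin{equation}\label{stein}
V(y)=\E\,(X-iy)e^{i\la X,y\ra}.\qquad\text{For }\chi(y)=e^{|y|^2/2}\,\E e^{i\la X,y\ra}\text{ we have }\nabla\chi(y)=ie^{|y|^2/2}V(y).
\end{equation}
The point of the next lemma is that $V(y)$ can be recovered from a very noisy observation of $y$. Its last step follows the usual proof of the dual Sudakov inequality \cite{LT}.

\begin{lemma}\label{entropy}
For all $R,\sigma>0$, the set $V(RB_2^n)$ can be covered by $2\exp(nR^2/\sigma^2)$ balls of radius $C(R,\sigma)\sqrt{\Delta+1/n}$, where $C(R,\sigma)$ is non-decreasing in $R$.
\end{lemma}

\begin{proof}
By isotropy, $|\E X\phi|\le\|\phi\|_2$ for every scalar variable $\phi$. If $\phi$ is real and $|\phi|\le1$, the matrix $\E\,\phi\,(XX^\top-I)$ has operator norm at most $2$ and nuclear norm at most $n\Delta$. Its squared Hilbert--Schmidt norm is therefore at most $2n\Delta$. Since
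\[
DV(y)=i\,\E(XX^\top-I)e^{i\la X,y\ra}+y\,\big(\E Xe^{i\la X,y\ra}\big)^\top,
\]
we get $\|DV(y)\|_{HS}^2\le8n\Delta+2|y|^2$ for all $y$. Let $|y|\le R$ and $\tilde y=y+\sigma g/\sqrt n$. The Gaussian Poincar\'e inequality gives
\[
\E|V(\tilde y)-\E V(\tilde y)|^2\le\sigma^2\big(8\Delta+2(R^2+\sigma^2)/n\big).
\]
Integrating in $g$ first, we find
\[
\E V(\tilde y)=\E\big((1+\sigma^2/n)X-iy\big)e^{i\la X,y\ra}e^{-\sigma^2|X|^2/2n}.
\]
Also $\|e^{-\sigma^2|X|^2/2n}-e^{-\sigma^2/2}\|_2^2\le\sigma^2\Delta/2$. Consequently
\[
\E|e^{\sigma^2/2}V(\tilde y)-V(y)|^2\le\rho^2,\qquad\text{where }\rho=C(R,\sigma)\sqrt{\Delta+1/n}.
\]

Let $V(y_1),\dots,V(y_k)$ be $5\rho$-separated, with $|y_j|\le R$. The sets $D_j=\{x:|e^{\sigma^2/2}V(x)-V(y_j)|\le2\rho\}$ are disjoint, and $\p(\tilde y_j\in D_j)\ge3/4$. The density of $\tilde y_j$ with respect to the law of $\sigma g/\sqrt n$ has second moment $\exp(n|y_j|^2/\sigma^2)$. By Cauchy--Schwarz, $\p(\sigma g/\sqrt n\in D_j)\ge\frac12\exp(-nR^2/\sigma^2)$. Summing over $j$ bounds $k$.
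\end{proof}

Since $\sigma$ is arbitrary, $\mathbf Q$ implies that $V(RB_2^n)$ has an $o(1)$-net of cardinality $e^{o(n)}$. Take the real and imaginary parts of such nets, scaled into $B_2^n$, for $R=1,\dots,R_n$, where $R_n\to\infty$ slowly. They form a small set $\cK_0$. By \eqref{stein}, $\chi(y+e)-\chi(y)\to0$ whenever $y,e$ are bounded and $e\perp\cK_0$. The characteristic function of $\la X,a\ra+\la g,b\ra$ at $1$ is $\chi(a)e^{-(|a|^2+|b|^2)/2}$. Hence, for $y$ in a bounded set, $\la X,y\ra$ is equivalent to $\la X,a(y)\ra+\la g,b(y)\ra$ provided that, uniformly,
\begin{equation}\label{criterion}
y-a(y)\perp\cK_0,\qquad\la a(y),a(y')\ra+\la b(y),b(y')\ra=\la y,y'\ra+o(1).
\end{equation}

We also use a Hilbert space form of the weak regularity lemma \cite{FK}.

\begin{lemma}\label{regular}
For every small $\cK$ there is a family $\mathcal S$ of $e^{o(n)}$ subspaces of dimension $o(n)$ with the following properties. For every $y\in B_2^n$ there is $E\in\mathcal S$ with $y-P_Ey\perp\cK$. The union of the unit balls of these subspaces has a small $o(1)$-net.
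\end{lemma}

\begin{proof}
Choose $d\to\infty$ with $d\log(d|\cK|)=o(n)$, and take all spans of at most $d$ elements of $\cK$. Start from $E=\{0\}$. If $|\la y-P_Ey,v\ra|>d^{-1/2}$ for some $v\in\cK$, add $v$ to $E$. This increases $|P_Ey|^2$ by more than $1/d$, so it happens at most $d$ times. Each unit ball has a $(1/d)$-net of cardinality at most $(3d)^d$.
\end{proof}

The choice $a(y)=P_Ey$ need not satisfy \eqref{criterion}, since the projection of one vector may correlate with the remainder of another. We therefore pass from $X$ to $g$ gradually.

\begin{proof}[Proof of Theorem~\ref{structure}]
Fix an integer $L$ and put $\cK_1=\cK_0\cup\cK$. Given $\cK_l$, let $\mathcal S_l$ be the family from Lemma~\ref{regular}, and obtain $\cK_{l+1}$ by adding the corresponding net to $\cK_l$. For $y=y_0\in B_2^n$ and $l=1,\dots,L$, choose $E_l\in\mathcal S_l$ so that
\[
d_l=P_{E_l}y_{l-1},\qquad y_l=y_{l-1}-d_l\perp\cK_l .
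\]
Put $d_{L+1}=y_L$. Then $y=\sum d_l$ and $\sum|d_l|^2=|y|^2$. For $l\le L$ the vector $d_l$ is within $o(1)$ of $\cK_{l+1}$. For $l\ge2$ we have $d_l\perp\cK_{l-1}$. So if $(d'_l)$ is the decomposition of another vector $y'$, then $\la d_l,d'_j\ra=o(1)$ whenever $|l-j|\ge2$.

Let $\theta_l=\pi(l-1)/2L$, $a(y)=\sum d_l\cos\theta_l$ and $b(y)=\sum d_l\sin\theta_l$. As $\theta_1=0$, we have $y-a(y)\perp\cK_1$. As $\theta_{L+1}=\pi/2$, the range of $a$ has a small $o(1)$-net. Finally,
\[
\la a(y),a(y')\ra+\la b(y),b(y')\ra-\la y,y'\ra=\sum_{l,j}\big(\cos(\theta_l-\theta_j)-1\big)\la d_l,d_j'\ra=O(L^{-2})+o(1).
\]
Now let $L\to\infty$ slowly, round $a$ to the net, and multiply both maps by a constant $1-o(1)$ to ensure $|a|^2+|b|^2\le1$. Then \eqref{criterion} holds.
\end{proof}

\section{Restricted isometry constants}\label{rip}

Let $G$ be a standard Gaussian $n\times N$ matrix, independent of everything else. Put
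\[
T_N=\{x\in\R^N:|x|^2=N,\ |\supp x|\le\kappa N\},\qquad T_N^K=\{x\in T_N:\|x\|_\infty\le K\}.
\]
Deleting the smallest $\eps$-fraction of the non-zero coordinates of $x$ changes it by at most $\sqrt\eps|x|$. In particular we may assume $m=\lfloor\kappa N\rfloor$. For $S\subset T_M$ we have $S^{N/M}\subset T_N^{\sqrt M}$. When such a product is used we assume that $M$ divides $N$. Otherwise one leaves fewer than $M$ coordinates equal to zero and rescales by $1+o(1)$.

Laws on $\R$ are compared in the quadratic Wasserstein distance. By $\hh$ we denote a vector of independent copies of $h$.

\begin{theorem}\label{gauss}
(a) For $h\in L_2$ and $r\ge0$,
\[
\frac1N\,\E\ext_{x\in T_N}\big(\la\hh,x\ra+r|Gx|\big)\longrightarrow P_\pm(h,r).
\]
The same holds for $T_N^K$ if $K\to\infty$ after $N\to\infty$.

(b) Let $\delta>0$ and let $\mathcal H$ be a compact family of laws. There are $\beta$, $M$ and a finite $S\subset T_M$ with $\log|S|\le\delta\beta M$ such that
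\[
f(h)=-\lim_N\frac1{\beta N}\,\E\log\sum_{x\in S^{N/M}}e^{-\beta(\la\hh,x\ra+|Gx|)}
\]
exists for all $h\in L_2$, satisfies $|f(h)-P_-(h,1)|\le\delta$ on $\mathcal H$, and satisfies
\begin{equation}\label{smooth}
f(h+h')+f(h-h')-2f(h)\ge-\beta M\|h'\|_2^2
\end{equation}
for every joint law of $(h,h')$.
\end{theorem}

In the rest of this section the hypotheses of Theorem~\ref{main2} are in force. By \cite[Theorem 1]{Ti}, under $\mathbf H(p)$ with $p>2$ one has $\|A\|^2\le C(N+\max_j|X_j|^2)$ with probability at least $1-1/n$, provided $X$ is centered and $N\ge2n$. Both provisos are met after multiplying the columns by random signs and adding $O(N)$ columns. So we can fix $C_0$ with $\p(\|A\|\le C_0\sqrt N/2)\to1$ and $\p(\|G\|>C_0\sqrt N)\le e^{-cN}$. Let
\[
\Omega=\{\|A\|\le C_0\sqrt N,\ \|G\|\le C_0\sqrt N\}.
\]
An event $D$ is \emph{typical} if $\p(\Omega\setminus D)\le e^{-cN}$ for large $N$. Here $c$ may depend on fixed parameters such as $\delta,K,R$, but not on the deterministic vectors or maps involved. We may thus intersect $e^{o(n)}$ typical events of the same kind.

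\begin{lemma}\label{replace}
Let $\xi,\xi'$ be equivalent processes, each of the form $\la X,a(y)\ra+\la g,b(y)\ra$ with bounded maps $a,b$. Let $\xi_j,\xi_j'$ be their copies built from the $j$-th columns of $A$ and $G$, and let $\psi$ be a bounded function of $y$. For fixed $K$ and $\delta$, it is typical that
\[
\ext_{x\in T_N^K}\ \sup_y\Big(\psi(y)+\frac1N\sum_jx_j\xi_j(y)\Big)
\]
changes by at most $\delta$ when $\xi$ is replaced by $\xi'$.
\end{lemma}

\begin{proof}
We make three changes, each with an arbitrarily small error on $\Omega$. First restrict $x$ and $y$ to nets of cardinality $e^{CN}$, where the distance between indices $y$ is measured through $\psi$ and the four maps. Next replace $\xi_j$ by its truncation $\bar\xi_j$ at the levels $\pm L$. The error is at most $\frac K{LN}\sum_j\xi_j(y)^2\le CK/L$. Finally, for a large fixed $\beta$, replace the two extrema by
\[
U=\pm\frac1{\beta N}\log\sum_x\Big(\sum_y\exp\Big(\beta N\psi(y)+\beta\sum_jx_j\bar\xi_j(y)\Big)\Big)^{\pm1}.
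\]
One column changes $U$ by at most $2KL/N$. By the bounded differences inequality, it remains to compare expectations.

We replace the $\xi_j$ one at a time. Given the other columns, $\pm\beta NU$ is a constant plus
\[
\log\int\Big(\int e^{\beta x_j\bar\xi_j(y)}d\nu_x(y)\Big)^{\pm1}d\nu(x),
\]
where $\nu,\nu_x$ are probability measures not depending on $\xi_j$. Both integrals lie in $[e^{-\beta KL},e^{\beta KL}]$. Approximate $t^{\pm1}$ and $\log t$ uniformly by polynomials. The expectation becomes a fixed linear combination of averages of terms $\E\exp(\sum_lt_l\bar\xi(y^l))$, with boundedly many $l$ and $|t_l|\le\beta K$. By equivalence, each replacement changes $\E U$ by $o(1/N)$, uniformly.
\end{proof}

By $\mathbf H(p)$, the laws of $\la X,z\ra$ with $|z|\le R$ lie in a fixed compact family. All the expectations in Theorem~\ref{gauss} are Lipschitz in $(h,r)$, so the convergence there is uniform over this family. Combine this with the truncation above, bounded differences and Gaussian concentration. For $K\ge K_0(\delta)$ and a deterministic $z\in B_2^n$, we find that typically
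\begin{equation}\label{fixed}
\Big|\frac1N\ext_{x\in T_N^K}\big(\la z,Ax\ra+\sqrt{1-|z|^2}\,|Gx|\big)-\Lambda_\pm(z)\Big|\le\delta .
\end{equation}
This remains true for $P_{E^\perp}G$ in place of $G$ if $\dim E=o(n)$. For the same reasons, when $\hh=A^\top z$ with $z$ bounded, the random variable whose mean defines $f$ is typically within any fixed distance of $f(\la X,z\ra)$.

Put $\Theta_\pm(v,s)=\max_{z\in B_2^n}\{\la z,v\ra+s\Lambda_\pm(z)\}$. This function is Lipschitz and positively homogeneous.

\begin{prop}\label{key}
Let $\delta\in(0,1)$, $R\ge1$ and $K\ge K_0(\delta,R)$. For deterministic $|v|\le R$ and $s\in[0,1]$, typically
\[
\Big|\ext_{x\in T_N^K}|v+sAx/N|-\Theta_\pm(v,s)\Big|\le C\delta ,
\]
where $C$ depends only on $\alpha$ and $C_0$.
\end{prop}

\begin{proof}
The case $s\le\delta$ is trivial on $\Omega$. By homogeneity, enlarging $R$, we may assume $s=1$. Write $r(z)=\sqrt{1-|z|^2}$ and $L_\pm=\ext_{x\in T_N^K}|v+Ax/N|$. The inequalities below hold typically.

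\smallskip\noindent\textbf{Step 1: lower bounds.}
Let $z$ attain $\Theta_\pm(v,1)$. Apply Lemma~\ref{regular} to $\cK=\cK_0\cup\{z,v/R\}$, and let $\eta\to0$ be its error of orthogonality. Let $\mathcal Y$ be the set of $y\in B_2^n$ with $|\la y,e\ra|\le\sqrt\eta$ for all $e\in\cK$. For $y\in\mathcal Y$ we have $|z+r(z)y|\le1+o(1)$. By \eqref{criterion}, $\la X,z+r(z)y\ra$ is equivalent to $\la X,z\ra+r(z)\la g,y\ra$ on $\mathcal Y$. Lemma~\ref{replace} gives
\[
L_\pm\ge\la z,v\ra+\frac1N\ext_x\Big(\la z,Ax\ra+r(z)\sup_{y\in\mathcal Y}\la y,Gx\ra\Big)-2\delta .
\]
For each $x$ there is $E\in\mathcal S$ such that $y'=P_{E^\perp}Gx/N$ satisfies $|\la y',e\ra|\le C_0\eta$ on $\cK$. Testing with $y=y'/\max(|y'|,C_0\sqrt\eta)$ yields
\[
\sup_{y\in\mathcal Y}\la y,Gx\ra\ge\min_{E\in\mathcal S}|P_{E^\perp}Gx|-o(N).
\]
For the lower sign, exchange the two minima and apply \eqref{fixed} to every $E$. For the upper sign, let $x$ attain the maximum in \eqref{fixed}. It can be chosen as a function of $A$ and $G^\top G$, so $Gx/|Gx|$ is uniform on the sphere. Hence $|P_EGx|\le\delta|Gx|$ for all $E\in\mathcal S$. In both cases $L_\pm\ge\Theta_\pm(v,1)-C\delta$.

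\smallskip\noindent\textbf{Step 2: the upper bound for $L_+$.}
Apply Theorem~\ref{structure} with $\cK=\{v/R\}$, and let $\mathcal C$ be the range of $a$. Lemma~\ref{replace}, with $\psi(y)=\la y,v\ra=\la a(y),v\ra+o(1)$, gives
\begin{equation}\label{upper}
L_\pm\le\ext_{x\in T_N^K}\ \max_{z\in\mathcal C}\big(\la z,v+Ax/N\ra+r(z)|Gx|/N\big)+2\delta .
\end{equation}
For the upper sign, exchange the two maxima and apply \eqref{fixed} to every $z\in\mathcal C$.

\smallskip\noindent\textbf{Step 3: the upper bound for $L_-$.}
Now we need one $x$ which is good for all $z\in\mathcal C$. Put $\Theta=\Theta_-(v,1)+2\delta$. Since $\Lambda_-(0)\ge0$, we have $0<\Theta\le R+C$. Fix $R_1=2+(R+C)/2\delta$. Take $\beta,M,S,f$ from Theorem~\ref{gauss}(b) for the laws of $\la X,q\ra$, $|q|\le R_1$, and let $K_0\ge2\sqrt M$. Put
\[
F(q)=\la q,v\ra+f(\la X,q\ra),\qquad\nu(q)=\sqrt{1+|q|^2}.
\]
By homogeneity of $P_-$, we have $F(q)\le(\Theta-2\delta)\nu(q)+\delta$ for $|q|\le R_1$. Also $F(0)\ge-\delta$. Hence a maximum point $q_0$ of $F-\Theta\nu$ on this ball satisfies $|q_0|\le R_1-1$ and $F(q_0)\le\Theta\nu(q_0)$.

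Let $d=\Theta q_0/\nu(q_0)$. For $|z|\le1$ and $0<t\le1$, maximality gives $F(q_0+tz)-F(q_0)\le t\la d,z\ra+\Theta t^2$. Then \eqref{smooth} gives
\begin{equation}\label{grad}
F(q_0-tz)-F(q_0)\ge-t\la d,z\ra-(\Theta+\beta M)t^2 .
\end{equation}
Let $H(x)=\la q_0,v+Ax/N\ra+|Gx|/N$, and let $\mu$ be the probability on $S^{N/M}$ proportional to $e^{-\beta NH}$. Fix a small $t>0$. The random version of $F$ is within $t^2$ of $F$ at $q_0$ and at all points $q_0-tz$ with $z\in\mathcal C'=\mathcal C\cup\{-q_0/R_1\}$. For these $z$, \eqref{grad} shows that
\[
\int e^{\beta Nt\la z,\,v+Ax/N-d\ra}d\mu(x)\le e^{(\Theta+\beta M+2)\beta Nt^2}.
\]
Also, if $t^2\le\delta$, then $\mu(H>F(q_0)+3\delta)\le|S|^{N/M}e^{-2\beta\delta N}\le e^{-\beta\delta N}$. Choose $t$ with $(R+C+\beta M+2)t\le\delta/2R_1$. Markov's inequality and a union bound produce an $x$ such that
\[
H(x)\le\Theta\nu(q_0)+3\delta,\qquad\la z,v+Ax/N-d\ra\le\delta/R_1\quad\text{for all }z\in\mathcal C'.
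\]
Taking $z=-q_0/R_1$ gives $|Gx|/N\le\Theta\nu(q_0)-\la q_0,d\ra+4\delta=\Theta/\nu(q_0)+4\delta$. So for every $z\in\mathcal C$,
\[
\la z,v+Ax/N\ra+r(z)\frac{|Gx|}N\le\Theta\,\frac{\la z,q_0\ra+r(z)}{\nu(q_0)}+5\delta\le\Theta+5\delta .
\]
Together with \eqref{upper}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Put $s(u)=\sqrt{1-|u|^2}$. Let $\Sigma_\pm(\eps)$ be the extremum of $\Theta_\pm(Au/\sqrt N,s(u))$ over $u\in B_2^N$ with $|\supp u|\le\eps N$. Fix $\delta$ and let $K\ge K_0=K_0(\delta,C_0)$. We claim that there is $\eps(K)>0$ such that, with probability tending to one,
\begin{equation}\label{unif}
\Big|\ext_{x\in T_N^K}\Big|\frac{Au}{\sqrt N}+s(u)\frac{Ax}N\Big|-\Theta_\pm\Big(\frac{Au}{\sqrt N},s(u)\Big)\Big|\le C\delta
\end{equation}
for all $u\in B_2^N$ with $|\supp u|\le\eps(K)N$.

Let $A'$ be an independent copy of $A$. We may assume that both have norm at most $C_0\sqrt N/2$. For $|J|\le\eps N$, let $A_J$ be obtained from $A$ by taking the columns in $J$ from $A'$. Then $\|A_J\|\le C_0\sqrt N$ and $|(A-A_J)x|\le C_0K\sqrt\eps\,N$ on $T_N^K$. If $u$ is supported in $J$, then $A_J$ is independent of $Au$, so Proposition~\ref{key} applies conditionally. The number of choices of $J$ and of $(u,s(u))$ in a $\delta$-net is at most $\exp(C\eps N\log(C/\eps\delta))$. For small $\eps$, a union bound proves \eqref{unif}.

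Let $\eps\le\eps(K_0)$ be small enough. If $|\supp u|\le\eps N$ and $x\in T_N^{K_0}$, then $|\la u,x\ra|\le K_0\sqrt{\eps N}$. So $u+s(u)x/\sqrt N$ is within $\delta$ of an $m$-sparse unit vector, and \eqref{unif} gives $\pm s_\pm/\sqrt N\ge\pm\Sigma_\pm(\eps)-C\delta$.

For the converse, choose $K_0<K_1<\cdots$ with $K_{l+1}^{-2}\le\min(\eps,\eps(K_l/\delta))$. For every $x'\in T_N$ there is $l\le\delta^{-2}$ such that the coordinates with $K_l<|x'_j|\le K_{l+1}$ form a vector of norm at most $\delta\sqrt N$. Let $\sqrt Nu$ consist of the larger coordinates, so that $|\supp u|\le N/K_{l+1}^2$. If the smaller coordinates have norm at least $\delta\sqrt N$, normalize them to get $x\in T_N^{K_l/\delta}$. Otherwise take any $x$ in this set. Then $x'/\sqrt N$ is within $C\delta$ of $u+s(u)x/\sqrt N$. Using \eqref{unif} for these finitely many $K$ gives $\pm s_\pm/\sqrt N\le\pm\Sigma_\pm(\eps)+C\delta$.

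Thus $\p(|s_\pm/\sqrt N-\Sigma_\pm(\eps)|>C\delta)\to0$ for every $\delta$ and all small $\eps$. Since $\Sigma_\pm$ is monotone, a diagonal argument finishes the proof.
\end{proof}

\section{Log-concave and other ensembles}\label{ens}

In all three cases of Theorem~\ref{main1}, we have $\mathbf Q$, $\mathbf H(p)$ with some $p>4$, and $\max_j||X_j|^2/n-1|\to0$ in probability. In case (ii) this follows from Rosenthal's inequality and the bound $\operatorname{Var}\la BX,X\ra\le Cn\|B\|^2$. In case (i) the marginals have exponential tails, and $X$ satisfies the Poincar\'e inequality with constant $C\log n$ \cite{K2}. This gives the concentration of the norms and $\Delta\le C\sqrt{\log n/n}$.

Hence Theorem~\ref{main2} applies. So does the restricted isometry theorem of \cite[Section 3]{GLPT}, by which $\delta_k(A/\sqrt n)\to0$ in probability whenever $k=o(N)$. We show next that sparse combinations of columns point in Gaussian directions.

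\begin{lemma}\label{sparse}
In all three cases, for fixed $R$ and $k=o(N)$,
\[
\sup\{|\la V(y),Au\ra|:\ |y|\le R,\ |u|\le1,\ |\supp u|\le k\}=o(\sqrt N)\quad\text{in probability}.
\]
\end{lemma}

\begin{proof}
Fix $\delta>0$. Since $\|A\|=O(\sqrt N)$, we may replace the real and imaginary parts of $V(y)$ by the points of a deterministic bounded $C\delta$-net $\cN$. By Lemma~\ref{entropy}, we can take $\log|\cN|=o(n)$.

In case (iii), $\p(|\la v,Au\ra|>\delta\sqrt N)\le2e^{-c\delta^2N}$ for fixed $v\in\cN$ and $u$. The sparse vectors $u$ have a $\delta$-net of cardinality $e^{o(N)}$, so a union bound suffices. In case (ii), truncation and the Bai--Yin theorem split $A$ into a matrix with bounded centered independent entries and a matrix of norm at most $\delta\sqrt N$. The same union bound applies to the first.

In case (i) we first improve the net. Put $V_\phi(y)=\E[X\phi(\la X,y\ra)-y\phi'(\la X,y\ra)]$. Then $V(\lambda y)$ corresponds to $\phi(t)=e^{i\lambda t}$, and
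\[
|V_\phi(y)|\le\|\phi(\la X,y\ra)\|_2+|y|\,\|\phi'(\la X,y\ra)\|_2 .
\]
Bounded continuous functions can be approximated by polynomials in the uniform norm with weight $e^{-c|t|}$. Approximating the derivative of $e^{it}$ and integrating, we find a polynomial $\pi$, of degree $d$ independent of $n$, with $|V-V_\pi|\le\delta$ on $RB_2^n$. Let $\lambda=n^{-1/(8d)}$. Replacing $\pi(t)$ by $\pi(\lambda^{-1}\sin\lambda t)$ changes $V_\pi$ by $o(1)$. It turns $V_\pi(y)$ into $\sum_{|l|\le d}a_lV(l\lambda y)$ with $|a_l|\le Cn^{1/8}$. Apply Lemma~\ref{entropy} with radius $d\lambda R$ and $\sigma=1$. Since $n^{1/8}\sqrt{\Delta+1/n}\to0$, we can take $\log|\cN|\le n^{1-2\theta}$ for some $\theta>0$.

For any $K$ we have $|\la v,Au\ra|\le K\sqrt k+(\sum_j\la X_j,v\ra^2\mathbf 1_{|\la X_j,v\ra|>K})^{1/2}$. Put $L=n^\theta$ and $\xi_j=\la X_j,v\ra^2\mathbf 1_{K<|\la X_j,v\ra|\le L}$. For a large fixed $K$, the exponential tails give
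\[
\E e^{c\xi_j/L}\le1+\frac cL\,\E\,\xi_je^{c|\la X_j,v\ra|}\le e^{c\delta^2/(2L)}.
\]
Hence $\p(\sum\xi_j>\delta^2N)\le e^{-c\delta^2N/(2L)}=o(1/|\cN|)$.

At most $CN/L^2$ of the numbers $|\la X_j,v\ra|$ exceed $L$. Let $\|x\|_\cN=\max_{v\in\cN}|\la v,x\ra|$. For a set $J$ of $l\le CN/L^2$ indices and a choice of signs, $Y=l^{-1/2}\sum_{j\in J}\pm X_j$ is isotropic and log-concave. By \cite{EL} combined with \cite{K2},
\[
\E\|Y\|_\cN\le(\log n)^C\,\E\|g\|_\cN\le(\log n)^Cn^{1/2-\theta}.
\]
The two-level concentration inequality for products of Poincar\'e measures \cite{BL} gives, with $\psi^2=C\log n$,
\[
\p(\|Y\|_\cN>\E\|Y\|_\cN+t)\le\exp\big(-c\min(t^2/\psi^2,\ t\sqrt l/\psi)\big).
\]
Take $t=C\psi\sqrt l\log N$ and a union bound over the at most $(2N)^l$ choices. With probability tending to one, for all such $l$ and all $v\in\cN$, the $l$-th largest of the $|\la X_j,v\ra|$ is at most $l^{-1/2}(\log n)^Cn^{1/2-\theta}$. The squares of these bounds sum to $o(N)$.
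\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
The symmetry $T_N=-T_N$ and Theorem~\ref{gauss} give $P_-(h,r)\le rP_-(0,1)$. Thus the choice $u=0$ in Theorem~\ref{main2} yields exactly the two claimed values. We show that no other $u$ does better.

Let $v=Au/\sqrt N$. By Lemma~\ref{sparse} and \cite{GLPT}, it suffices to consider sequences with $|u|\to\lambda$, $|v|\to\lambda\sqrt\alpha$ and $\sup_{|y|\le R}|\la V(y),v\ra|\to0$ for every $R$. We may assume $\lambda>0$. Put $s=\sqrt{1-\lambda^2}$ and write $z=z_0+tv/|v|$, with $z_0$ orthogonal to $v$. By \eqref{stein} and $\mathbf H(p)$, the law of $\la X,z\ra$ is within $o(1)$ of the law of $\la X,z_0\ra+tg_1$, uniformly in $z\in B_2^n$. Here $g_1$ is an independent standard Gaussian variable.

Let $\tilde G=(g,G)$, and for $x\in T_N$ let $\tilde x=(\lambda\sqrt N,sx)$. This vector is within $o(\sqrt N)$ of $T_{N+1}$. With $e=g/|g|$,
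\[
\sqrt{t^2+r^2}\,|\tilde G\tilde x|\ge t\lambda\sqrt N|g|+s\big(t\la G^\top e,x\ra+r|P_{e^\perp}Gx|\big).
\]
So Theorem~\ref{gauss} gives $t\lambda\sqrt\alpha+sP_+(h+tg_1,r)\le P_+(h,\sqrt{t^2+r^2})$. Therefore $\la z,v\ra+s\Lambda_+(z)\le\Lambda_+(z_0)+o(1)$, which settles the upper end.

For the lower end, restrict $z$ to multiples of $v$. This shows that $\Theta_-(v,s)$ is at least its value for a Gaussian $X$, up to $o(1)$. The latter depends only on $|v|$ and $s$, so we may replace $v$ by $\lambda g/\sqrt N$. By Proposition~\ref{key} it is then at least $\min_{x\in T_N}|\tilde G\tilde x|/N-o(1)$ in probability. By Theorem~\ref{gauss} this is at least $\Lambda_-(0)-o(1)$.
\end{proof}

\section{The proof of Theorem~\ref{gauss}}\label{gproof}

By homogeneity and continuity we may take $r=1$. All normalized quantities below, including $w(\gamma,h)$, are Lipschitz in the law of $h$, so we may assume that $h$ is bounded. As $w(\gamma,-h)=w(\gamma,h)$, we study the maximum of $\la\hh,x\ra\pm|Gx|$. For $\beta>0$ and a finite subset $S$ of the sphere of radius $\sqrt N$, put
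\[
F_S=\E\log\sum_{x\in S}e^{\beta(\la\hh,x\ra\pm|Gx|)} .
\]
We write $\Gamma(\phi)$ for the integral of $\phi$ against a random probability measure $\Gamma$. Independent samples $x^1,x^2,\dots$ from $\Gamma$ are called replicas, and ``under $\Gamma$'' refers to their law $\E\Gamma^{\otimes\infty}$. Their overlaps are $R_{ij}=\la x^i,x^j\ra/N$.

\subsection{Cascades and tilting}

Laws on $[0,1]$ are identified with their distribution functions. Call $\zeta$ \emph{simple} if $\zeta=\zeta_i$ on $[t_{i-1},t_i)$, where $0=t_0<\dots<t_l=1$ and $0<\zeta_1<\dots<\zeta_l<1$. The Ruelle cascade $\Gamma_\zeta$ is a random probability on the leaves of a tree of depth $l$. Two leaves branching at depth $i$ have overlap $t_i$, and the overlap of two replicas has law $\zeta$. Let $Z$ be an independent vector-valued Gaussian field on the leaves, whose coordinates are independent and have the overlap as covariance. Given $\phi$, put $\Psi(1,\cdot)=\phi$ and
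\begin{equation}\label{rec}
\Psi(t,u)=\zeta_i^{-1}\log\E\exp\big(\zeta_i\Psi(t_i,u+\sqrt{t_i-t}\,g)\big),\qquad t_{i-1}\le t<t_i .
\end{equation}
We use the following known facts.

\smallskip\noindent\textbf{(A)} \cite[Lemma 3]{PT}. The variable $\log\Gamma_\zeta(e^{\phi(Z)})$ has mean $\Psi(0,0)$ and variance at most $C(\zeta)$. Tilting $\Gamma_\zeta$ by $e^{\phi(Z)}$ preserves the law of the overlap array. Under the tilted measure, $Z$ is generated along the tree by the Markov chain whose $i$-th step, from $u$ to $u'$, has density $e^{\zeta_i(\Psi(t_i,u')-\Psi(t_{i-1},u))}$ relative to the Gaussian step. This is proved there when $\E e^{\phi(g)}<\infty$. It extends to all $\phi$ with $\Psi(0,0)<\infty$ by monotone convergence.

\smallskip\noindent\textbf{(B)} \cite[Chapter 2]{Pa}. Let $R$ be an exchangeable non-negative definite array with unit diagonal. Suppose it satisfies the Ghirlanda--Guerra (GG) identities: for each $l$, given $(R_{ij})_{i,j\le l}$, the law of $R_{1,l+1}$ is $l^{-1}(\mathrm{Law}(R_{12})+\sum_{j=2}^l\delta_{R_{1j}})$. Then $R_{12}\ge0$. If $\zeta$ is the law of $R_{12}$, then $R$ is the limit in law of the arrays of $\Gamma_{\zeta^j}$, for any simple $\zeta^j\to\zeta$.

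\begin{lemma}\label{tilt}
Let $\Gamma$ run through a sequence of random probability measures, and let $\Gamma'$ be $\Gamma$ tilted by $e^{\psi}$, where $\psi$ is a random function. Suppose that $\E\Gamma(\psi^2)+\E\Gamma'(\psi^2)$ is bounded. Then events involving finitely many replicas whose probability tends to $0$ under $\Gamma$ have the same property under $\Gamma'$.

Suppose also that an array, formed by the $\psi(x^i)$ and by other random functions of one or two replicas, converges in law under $\Gamma$. Then it converges in law under $\Gamma'$, and $\E\log\Gamma(e^\psi)$ converges. Both limits depend only on the limiting law under $\Gamma$.
\end{lemma}

\begin{proof}
By Jensen's inequality, $\Gamma(\psi)\le\log\Gamma(e^\psi)\le\Gamma'(\psi)$, so $\log\Gamma(e^\psi)$ is bounded in $L_2$. Let $\psi_K$ be the truncation of $\psi$ at $\pm K$. Then
\[
\Gamma(|e^\psi-e^{\psi_K}|)/\Gamma(e^\psi)\le\Gamma'(\psi>K)+e^{-K}/\Gamma(e^\psi).
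\]
The right side tends to zero in probability as $K\to\infty$, uniformly along the sequence. Also $-\Gamma(|\psi|)\le\log\Gamma(e^{\psi_K})\le\log(1+\Gamma(e^\psi))$. So we may assume that $\psi$ is bounded. The first claim is then obvious. The second follows on approximating the logarithm and the negative powers of $\Gamma(e^\psi)$ by polynomials.
\end{proof}

We consider Gibbs measures $\Gamma$ proportional to $\exp(\pm b|Gx|+U(x))$ on $S$. Here $|S|\le e^{CN}$, the number $\ell$ of rows of $G$ is of order $N$, $b$ is of order one, and $U$ is independent of $G$. Since $\p(\min_S|Gx|\le t\sqrt{\ell N})\le|S|(\sqrt e\,t)^\ell$,
\begin{equation}\label{moments}
\|G\|/\sqrt N\quad\text{and}\quad\max_{x\in S}N/|Gx|\quad\text{are bounded in every $L_q$ as }N\to\infty .
\end{equation}
A sequence of such measures is \emph{regular} if, under $\Gamma$, the overlaps converge in law to a GG array and $|Gx|/N$ converges in probability to a constant $a$. By \eqref{moments}, $a>0$.

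Regularity is enforced by a standard perturbation. Let $\omega_0,\omega_1,\dots$ be independent and uniform on $[1,2]$. Multiply $b$ by $1+\omega_0N^{-1/8}$, and add $N^{1/3}\sum_{j\ge1}2^{-j}\omega_jg_j(x)$ to $U$, where the $g_j$ are independent Gaussian fields with covariances $R_{12}^j$. This changes the mean of the log-partition function $\varphi$ by $o(N)$. In both applications below, $\operatorname{Var}\varphi=O(N)$ uniformly for bounded parameters, by (A) and the Gaussian Poincar\'e and Efron--Stein inequalities.

By \cite[Theorem 3.2]{Pa}, whose proof uses only this bound and $R_{11}=1$, the errors in the GG identities tend to zero on average over $\omega$. The same holds for the fluctuations of $|Gx|/N$. Indeed, $\varphi$ is convex in $b$, and $\varphi'=\pm\Gamma(|Gx|)$ has mean $O(N)$. The average of $\E\varphi''=\E\operatorname{Var}_\Gamma|Gx|$ over $\omega_0$ is therefore $O(N^{9/8})$. Convexity also gives, with $y=N^{-1/4}$,
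\[
\E|\varphi'(b)-\E\varphi'(b)|\le\E\varphi'(b+y)-\E\varphi'(b-y)+C\sqrt N/y,
\]
and the average of this is $O(N^{7/8})$. By Markov's inequality and compactness we obtain the following principle.

\smallskip\noindent\textbf{(C)} Let $D_N(\omega)$ be bounded above. To prove $\limsup\E_\omega D_N\le d$, it suffices to prove $\limsup D_N(\omega^N)\le d$ for every subsequence and every choice of parameters $\omega^N$ along which the measures are regular.

\subsection{Adding rows}

\begin{lemma}\label{rows}
Let $\Gamma$ be regular, with coefficient $b_N\to b>0$, with $\ell/N\to\alpha'>0$, and with limiting overlap law $\zeta$. Form $G'$ by adding a fixed number $k\ge1$ of independent rows to $G$. Let $\Gamma'$ be the Gibbs measure for $G'$ and $b_N'$, where $N(b_N'-b_N)\to b'$. Put
\[
a(t)=a\mp b\int_t^1\zeta,\qquad\rho(t)=\alpha'\int_0^t\frac{ds}{a(s)^2}.
\]
Then $a(t)>0$ on $[0,1]$ and $\rho(1)=1$. The mean of the log-partition function changes by
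\[
\pm\Big(b'a+\frac{kb}2\int_0^1\frac{dt}{a(t)}\Big)+o(1).
\]
Under $\Gamma'$, the overlaps have the same limiting law as under $\Gamma$, and $|G'x|/N\to a$. Moreover $Q_{12}-\rho(|R_{12}|)\to0$ in probability, where $Q_{12}$ is the cosine of the angle between $G'x^1$ and $G'x^2$.
\end{lemma}

\begin{proof}
Positivity needs proof only for the upper sign. Gaussian integration by parts gives
\[
\E\Gamma(|Gx|^2)=\ell N+b_NN\,\E\Gamma^{\otimes2}\Big(|Gx^1|-R_{12}\frac{\la Gx^1,Gx^2\ra}{|Gx^2|}\Big).
\]
The mean of $|R_{12}|$ tends to $1-\int_0^1\zeta$. Hence $a^2\ge\alpha'+ba\int_0^1\zeta$, that is $a(0)\ge\alpha'/a>0$.

Let $\sqrt NZ(x)\in\R^k$ be the new coordinates of $G'x$. Then $\Gamma'$ is $\Gamma$ tilted by $e^\psi$, where
\[
\pm\psi(x)=(b_N'-b_N)|G'x|+\frac{b_NN|Z(x)|^2}{|G'x|+|Gx|}.
\]
Under $\Gamma$, given the replicas, $Z$ is a Gaussian field with covariance $R$. The measure $\Gamma'$ depends on $G'$ only through $G'^\top G'$. So under $\Gamma'$, the joint law of $(R_{12},G'x^1,G'x^2)$ is invariant under a common rotation of the two vectors. By these observations and \eqref{moments}, $\psi$ is bounded in $L_2$ under both measures. This bound does not use regularity.

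Under $\Gamma$ we have $\pm\psi=b'a+b|Z|^2/(2a)+o(1)$ in probability. By Lemma~\ref{tilt} and (B), all the limits involving $R$ and $Z$ may be computed on cascades with simple $\zeta^j\to\zeta$, using $\phi(u)=\pm b|u|^2/(2a)$. For a simple $\zeta$ with $a(t)>0$, the Gaussian integrals in \eqref{rec} give
\[
\Psi(t,u)=\pm\frac b2\Big(\frac{|u|^2}{a(t)}+k\int_t^1\frac{ds}{a(s)}\Big).
\]
The $i$-th step of the chain in (A), started at $u$, is Gaussian with mean $u\,a(t_i)/a(t_{i-1})$ and variance $(t_i-t_{i-1})a(t_i)/a(t_{i-1})$ in each coordinate. After division by $a(t_i)$, the chain is thus a centered Gaussian walk with variance $\int_0^{t_i}a(s)^{-2}ds$. Letting $\zeta^j\to\zeta$ gives the stated increment and the law of the overlaps. It also shows that, in the limit under $\Gamma'$ and given $R_{12}=t$, the pair $(Z_1(x^1),Z_1(x^2))$ is centered Gaussian with variances $a^2\rho(1)/\alpha'$ and covariance $a^2\rho(t)/\alpha'$.

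On the other hand, $|G'x|/N\to a$ under $\Gamma'$ by Lemma~\ref{tilt}. By rotation invariance, in any subsequential limit and given $(R_{12},Q_{12})$, the same pair is centered Gaussian with variances $a^2/\alpha'$ and correlation $Q_{12}$. Comparing second moments gives $\rho(1)=1$ and $\E[Q_{12}|R_{12}]=\rho(R_{12})$. Comparing the conditional means of $Z_1(x^1)^2Z_1(x^2)^2$ gives $\E[Q_{12}^2|R_{12}]=\rho(R_{12})^2$. Hence $Q_{12}=\rho(R_{12})$.
\end{proof}

The expression defining $\cE_\pm$ is convex in $D$. So an admissible $D$ is optimal if
\begin{equation}\label{station}
\alpha\int_0^1\Big(D\pm\int_t^1\gamma\Big)^{-2}dt=1 .
\end{equation}
Replacing $D$ by $D+\|\gamma-\gamma'\|_1$ shows that $\cE_\pm$ is $\frac12$-Lipschitz in $L_1$. Clearly $w(\cdot,h)$ is as well.

\begin{lemma}\label{dual}
For laws $\zeta,\eta$ on $[0,1]$ with quantile functions $\zeta^{-1},\eta^{-1}$,
\[
\cE_-(\beta\zeta)-\cE_+(\beta\eta)\le\frac\beta2\Big(1-\int_0^1\zeta^{-1}(u)\,\eta^{-1}(u)\,du\Big).
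\]
\end{lemma}

\begin{proof}
By continuity assume that $t(u)=\zeta^{-1}(u)$ and $s(u)=\eta^{-1}(u)$ are diffeomorphisms of $[0,1]$. Given $D>0$, put $L(u)=D+\beta\int_{s(u)}^1\eta$ and $K(u)=D'-\beta\int_{t(u)}^1\zeta$, with $D'$ chosen so that $K(0)L(0)=\alpha$. Then $K>0$, $dK=\beta u\,dt$ and $dL=-\beta u\,ds$. The function $\phi=KL-\alpha-\alpha\log(KL/\alpha)$ is non-negative and is $O(u^2)$ at zero. Integration by parts shows that $\int_0^1d\phi/(\beta u)\ge0$. A second integration by parts gives
\begin{align*}
\int_0^1\frac{d\phi}{\beta u}&=\int L\,dt-\int K\,ds-\alpha\int\frac{dt}K+\alpha\int\frac{ds}L\\
&=\Big(D+\alpha\int\frac{ds}L\Big)-\Big(D'+\alpha\int\frac{dt}K\Big)+\beta\Big(1-\int_0^1t(u)s(u)\,du\Big).
\end{align*}
The second bracket is at least $2\cE_-(\beta\zeta)$. Now take the infimum over $D$.
\end{proof}

\subsection{Upper and lower estimates}

For a simple $\eta$ put $\Phi_S(\eta)=\E\log\Gamma_\eta\big(\sum_{x\in S}e^{\beta\la x,\hh+Z\ra}\big)$. By \eqref{rec}, $\Phi_{S^j}=j\Phi_S$.

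\begin{prop}\label{interp}
If $|S|\le e^{CN}$, then for fixed $\beta$ and a fixed simple $\eta$,
\[
F_S\le\Phi_S(\eta)\pm\beta N\cE_\pm(\beta\eta)+o(N).
\]
\end{prop}

\begin{proof}
Let $G_\ell$ consist of the first $\ell$ rows of $G$. For $t\in[0,n]$, let $F(\ell,t)$ be the perturbed version of
\[
\E\log\Gamma_\eta\Big(\sum_{x\in S}\exp\beta\big(\la x,\hh+\sqrt{1-t/n}\,Z\ra\pm\sqrt{\ell/n}\,|G_\ell x|\big)\Big).
\]
For $\ell\le t\le\ell+1$ put $F(t)=(\ell+1-t)F(\ell,t)+(t-\ell)F(\ell+1,t)$. Then $F(n)=F_S+o(N)$ and $F(\eps n)=\Phi_S(\eta)+O(\sqrt\eps N)+o(N)$. It suffices to show, for every $\eps>0$ and every sequence of non-integer $t\in[\eps n,n]$, that
\begin{equation}\label{deriv}
\limsup\E_\omega F'(t)\le\pm\frac\beta\alpha\,\cE_\pm(\beta\eta).
\end{equation}
The derivative $F'(t)$ is $F(\ell+1,t)-F(\ell,t)$ plus a convex combination of $\partial_tF(\ell,t)$ and $\partial_tF(\ell+1,t)$. The difference is bounded, by the $L_2$ bound in the proof of Lemma~\ref{rows}. By Gaussian integration by parts, each partial derivative equals
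\[
-\frac{\beta^2N}{2n}\big(1-\E\,R_{12}\tilde R_{12}\big).
\]
Here $\tilde R_{12}$ is the overlap of the leaves, and the mean is under the corresponding Gibbs measure on pairs of a point and a leaf. By (C) we may assume that the marginal on $S$ for $(\ell,t)$ is regular, and that $t/n\to\theta$.

Apply Lemma~\ref{rows} with $k=1$, $\alpha'=\theta\alpha$, $b=\beta\sqrt\theta$ and $b'=\beta/(2\alpha\sqrt\theta)$. Put $D=a/\sqrt\theta$, so that $a(s)=\sqrt\theta\,(D\mp\beta\int_s^1\zeta)$. The identity $\rho(1)=1$ is \eqref{station} for $\cE_\mp(\beta\zeta)$. The increment in Lemma~\ref{rows} therefore equals $\pm(\beta/\alpha)\cE_\mp(\beta\zeta)+o(1)$.

In both Gibbs measures, $R_{12}$ has limiting law $\zeta$, and $\tilde R_{12}$ has law $\eta$ by (A). By the rearrangement inequality,
\[
\limsup F'(t)\le\frac\beta\alpha\Big(\pm\cE_\mp(\beta\zeta)-\frac\beta2\Big(1-\int_0^1\zeta^{-1}\eta^{-1}\Big)\Big).
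\]
Lemma~\ref{dual} now gives \eqref{deriv}. For the lower sign it is used with $\zeta$ and $\eta$ exchanged.
\end{proof}

\begin{prop}\label{cavity}
For a fixed finite subset $S$ of the sphere of radius $\sqrt M$ in $\R^M$,
\[
\frac1NF_{S^{N/M}}\longrightarrow\mathcal P:=\inf_{\eta\ \mathrm{simple}}\Big\{\frac{\Phi_S(\eta)}M\pm\beta\cE_\pm(\beta\eta)\Big\}.
\]
\end{prop}

\begin{proof}
The upper bound is Proposition~\ref{interp}. Let $J=N/M$, and let $F_j$ be the perturbed version of $F_{S^j}$ with $\lfloor jn/J\rfloor$ rows. We show that, for every sequence $j\to\infty$ with $j<J$,
\begin{equation}\label{step}
\liminf\E_\omega(F_{j+1}-F_j)\ge M\mathcal P-\beta/\sqrt\alpha .
\end{equation}
Summing over $\sqrt J\le j<J$ then gives the lower bound with error $\beta/(M\sqrt\alpha)$. Replacing $S$ by its powers removes this error.

In $F_{j+1}$ we may use the perturbation of $F_j$ at a cost $o(1)$. Indeed, the coefficients of $|Gx|$ differ by $O(j^{-9/8})$, and the covariances of the added Gaussian fields differ uniformly by $O(j^{-1/3})$. We pass from $F_j$ to $F_{j+1}$ by adding $k$ rows, where $|k-\alpha M|\le1+o(1)$, and then $M$ columns. We may assume that $M$ is large enough to make $k\ge1$. Both increments are bounded below, by Jensen's inequality and the moment bounds on $\psi$ above and below. So by (C) we may assume that the measure of $F_j$ is regular and that $k$ is constant.

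Apply Lemma~\ref{rows} with $b=\beta$, $b'=0$ and $\alpha'=\alpha$. Since $\int_0^1dt/a(t)\le\alpha^{-1/2}$, the rows contribute at least
\[
\pm\frac{\beta\alpha M}2\int_0^1\frac{dt}{a(t)}-\frac\beta{\sqrt\alpha}+o(1).
\]

Let $G''$ be the new columns and $\hh'$ the new part of the field. The columns contribute $\E\log\Gamma'(e^\psi)$, where
\[
\psi(x)=\log\sum_{\sigma\in S}\exp\big(\beta\la\hh',\sigma\ra\pm(\beta+o(1))(|G'x+G''\sigma|-|G'x|)\big).
\]
The field $Z(x)=G''^\top G'x/|G'x|$ is conditionally Gaussian with covariance $Q$, and
\[
|G'x+G''\sigma|-|G'x|=\frac{2|G'x|\la Z(x),\sigma\ra+|G''\sigma|^2}{|G'x+G''\sigma|+|G'x|}.
\]
By \eqref{moments}, $\psi$ has bounded moments under $\Gamma'$. Since $|G'x|/(jM)\to a$, it follows that $\psi-\psi_0\to0$ in $L_2$, where
\[
\psi_0(x)=\pm\frac{\beta\alpha M}{2a}+\log\sum_{\sigma\in S}e^{\beta\la\sigma,\hh'\pm Z(x)\ra}.
\]
By Jensen's inequality for the measure tilted by $e^{\psi_0}$, and by Cauchy--Schwarz,
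\[
\log\Gamma'(e^\psi)\ge\log\Gamma'(e^{\psi_0})-\Gamma'\big((\psi-\psi_0)^2\big)^{1/2}\,\Gamma'(e^{2\psi_0})^{1/2}\,\Gamma'(e^{-\psi_0}).
\]
The last term has mean $o(1)$, because $\psi_0$ has bounded exponential moments of all orders. These moments also verify the hypothesis of Lemma~\ref{tilt} for $\psi_0$. By Lemma~\ref{rows}, $Q$ converges to the array $\rho(R)$. This is a GG array with marginal $\eta=\zeta\circ\rho^{-1}$. By (B) and Lemma~\ref{tilt}, the columns contribute at least $\pm\beta\alpha M/(2a)+\lim_i\Phi_S(\eta^i)+o(1)$, for simple $\eta^i\to\eta$.

Finally put $D=\alpha/a$. Since $a'(t)=\pm\beta\zeta(t)$ and $\rho'(t)=\alpha/a(t)^2$, we have $D\pm\beta\int_{\rho(t)}^1\eta=\alpha/a(t)$. The substitution $s=\rho(t)$ shows that $D$ satisfies \eqref{station} for $\cE_\pm(\beta\eta)$, and that
\[
\cE_\pm(\beta\eta)=\frac\alpha{2a}+\frac\alpha2\int_0^1\frac{dt}{a(t)}.
\]
Adding the two contributions proves \eqref{step}.
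\end{proof}

\begin{proof}[Proof of Theorem~\ref{gauss}]
Let $\eta$ be simple and $\gamma=\beta\eta$. Let $\Psi$ be given by \eqref{rec}, with the values of $\gamma$ as exponents and $\phi(u)=\max_{x\in S}\la x,u\ra$. By (A),
\[
0\le\Phi_S(\eta)-\beta\,\E\Psi(0,\hh)\le\log|S| .
\]
We use the control representation of \cite{AC}. The function $\Psi$ solves $\partial_t\Psi+\frac12(\operatorname{tr}\nabla^2\Psi+\gamma|\nabla\Psi|^2)=0$. By It\^o's formula, for every bounded progressive process $u$ in any filtration,
\[
\E\Big[\phi\Big(\hh+B_1+\int_0^1\gamma u\,dt\Big)-\frac12\int_0^1\gamma|u|^2dt\Big]\le\E\Psi(0,\hh),
\]
with equality for the feedback control $u=\nabla\Psi$. Write $\phi$ as a maximum over an $S$-valued variable $Y$, and optimize over $u$ first. This gives
\[
\E\Psi(0,\hh)=W_S(\gamma):=\sup_Y\E\Big[\la Y,\hh+B_1\ra+\frac12\int_0^1\gamma(t)\,\big|\E[Y|\cF_t]\big|^2dt\Big].
\]

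If $S\subset T_N$, choosing a coordinate uniformly at time zero shows that $W_S(\gamma)\le Nw(\gamma,h)$. Apply Proposition~\ref{interp} to an $\eps\sqrt N$-net of $T_N$. Let $N\to\infty$, then $\beta\to\infty$ with $\gamma$ fixed, then $\eps\to0$. Such $\gamma$ are dense in $L_1$ among the admissible ones, so
\[
\limsup\frac1N\,\E\max_{x\in T_N}\big(\la\hh,x\ra\pm|Gx|\big)\le\inf_\gamma\{w(\gamma,h)\pm\cE_\pm(\gamma)\}.
\]

Conversely, let $S$ be a $\beta^{-2}\sqrt M$-net of $T_M$ with $\log|S|\le CM\log\beta$. Take $M$ independent copies of an admissible scalar triple $(h,B,Y)$. By the law of large numbers, the vector of the $Y$'s is within $o(\sqrt M)$ of $T_M$ in $L_2$. Rounding it to $S$ shows that $\liminf_MW_S(\gamma)/M\ge w(\gamma,h)-C/\beta$ for $\gamma\le\beta$. This is uniform in $\gamma$, because these functions form a compact subset of $L_1$ and both sides are $\frac12$-Lipschitz. By Proposition~\ref{cavity},
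\[
\limsup_{M\to\infty}\Big|\lim_N\frac{F_{S^{N/M}}}{\beta N}-\inf_{\gamma\le\beta}\{w(\gamma,h)\pm\cE_\pm(\gamma)\}\Big|\le\frac{C\log\beta}\beta .
\]
Since $S^{N/M}\subset T_N^{\sqrt M}$, letting $\beta\to\infty$ proves (a). It also proves the approximation in (b), which is uniform on $\mathcal H$ by the Lipschitz property in $h$.

To prove \eqref{smooth}, replace $h$ by $h+th'$ in $\Phi_S(\eta)$. The second derivative in $t$ is the mean of a Gibbs variance of $\beta\la x,\hh'\ra$. It is at most $\beta^2M^2\|h'\|_2^2$. The resulting upper bound on second differences survives the infimum over $\eta$ in Proposition~\ref{cavity}. Dividing by $-\beta M$ gives \eqref{smooth}.
\end{proof}

\section{Optimality}\label{opt}

We show that the marginals in Theorem~\ref{main1} and the sample term in Theorem~\ref{main2} are both needed. Let $t_\kappa(h)^2=\int_0^\kappa(h^*)^2$, where $h^*$ is the decreasing rearrangement of $|h|$. By Theorem~\ref{gauss}, $P_+(h,0)=t_\kappa(h)$. The choice $\gamma=0$ gives the bounds of Chevet and Gordon (see \cite{LT}):
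\[
\sqrt\alpha-t_\kappa(g_1)\le\Lambda_-(0)\le\Lambda_+(0)\le\sqrt\alpha+t_\kappa(g_1),\qquad t_\kappa(g_1)^2\asymp\kappa\log(e/\kappa).
\]

\noindent\textbf{1. The upper end is not universal, even for log-concave vectors.}
Let $X$ have independent two-sided exponential coordinates. Then $\Lambda_+(e_1)^2\asymp\kappa\log^2(e/\kappa)$. If $\kappa/\alpha$ is fixed and $\alpha$ is small, this exceeds the Gaussian value $\Lambda_+(0)^2$ by a factor of order $\log(1/\alpha)$.

\medskip\noindent\textbf{2. Under the hypotheses of Theorem~\ref{main2}, the lower end is not universal either.}
Let $n=d^2$ and $X=d\,\theta\otimes\theta'$, where $\theta,\theta'$ are independent and uniform on $S^{d-1}$. Then $X$ is isotropic, $|X|=\sqrt n$, and $\mathbf H(p)$ holds for every $p$. The Poincar\'e inequality on the spheres gives $\Delta\le C/\sqrt d$.

Let $e=X_1/\sqrt n$. For $j\ge2$, the variables $h_j=\la X_j,e\ra$ are independent and converge in law to a product $g_1g_2$ of independent Gaussians. Take $\alpha=t_\kappa(g_1g_2)^2\asymp\kappa\log^2(e/\kappa)$. Let $x$ be the unit vector proportional to $(h_j)$ on the $m-1$ indices $j\ge2$ where $|h_j|$ is largest, and zero elsewhere. Then $\la Ax,e\ra^2/n\to1$. Given $X_1$ and all the $h_j$, the vectors $P_{e^\perp}X_j$ are independent and centered. Hence $\E|P_{e^\perp}Ax|^2\le n$. Cancelling the component of $Ax$ along $e$ by a multiple of $X_1$ gives
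\[
s_-^2\big(1+\la Ax,e\ra^2/n\big)\le|P_{e^\perp}Ax|^2 .
\]
So $s_-/\sqrt N$ cannot converge to a constant larger than $\sqrt{\alpha/2}$. On the other hand, $\Lambda_-(0)/\sqrt\alpha\to1$ as $\kappa\to0$. Thus one cannot take $u=0$ in Theorem~\ref{main2}.

\end{document}
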